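# Optimal convergence rates of adaptive space-time finite elements for non-autonomous parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of parabolic equations often vary rapidly in small parts of the space-time cylinder, which calls for meshes that are refined locally in both variables. For elliptic equations the standard adaptive finite element loop is known to converge at the best possible rate. We prove the corresponding result for parabolic equations. The scheme is the time-upwind Galerkin method on locally refined, parabolically scaled meshes, steered by the residual estimator and Dörfler marking. It converges linearly for every marking parameter, and at the optimal rate for small parameters. The result covers elements of any degree for linear equations with time-dependent coefficients, and elements of degree one in space for strongly monotone quasilinear equations. The proof combines a temporal $H^{1/2}$-setting, a discrete coercivity estimate, and an averaging argument that replaces quasi-orthogonality.

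## 1. Introduction

In laser welding, a concentrated heat source travels across a workpiece. The temperature changes quickly near the beam and slowly elsewhere, so a simulation should use fine cells and short time steps only along the path of the beam. A model for the temperature $u$ is

$$
\begin{cases}
\partial_tu-\nabla\cdot a(t,x,\nabla u)+b(t,x,u,\nabla u)=f&\text{in }(0,\infty)\times\Omega,\\
u=0&\text{on }(0,\infty)\times\partial\Omega,\\
u(0)=u_0&\text{in }\Omega .
\end{cases}\tag{1.1}
$$

The assumptions on the data are given in Section 2. A suitable mesh is rarely known in advance, and it is usually generated by the loop

$$
\text{solve}\ \to\ \text{estimate}\ \to\ \text{mark}\ \to\ \text{refine}.\tag{1.2}
$$

One then asks whether the error decays, in terms of the number of elements, as fast as on the best possible sequence of meshes.

For elliptic equations the answer is yes. The theory was developed in [7, 2, 20, 4], extended to quasilinear equations with a potential in [12], and put in axiomatic form in [3]. Convection-stabilized methods are treated in [8].

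Less is known for parabolic equations. Adaptive time stepping schemes that reach a prescribed tolerance are given in [15], and plain convergence of an adaptive space-time least squares method is proved in [11]. Neither result provides optimal rates. Such rates are known for tensor product wavelet methods [18], and for adaptivity in time alone, with a fixed spatial mesh [10]. The method in [21] combines wavelets in time with finite elements in space and converges linearly under a saturation assumption. Closest to our setting is [6], which uses the fractional formulation of [19] to construct a method that is quasi-optimal on each given locally refined mesh. To our knowledge, optimal rates for a finite element loop (1.2) with local refinement in both space and time have remained an open problem, even for the heat equation.

There are two difficulties. First, the norm of the usual solution space
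$$
H^1\bigl((0,T);H^{-1}(\Omega)\bigr)\cap L^2\bigl((0,T);H^1_0(\Omega)\bigr)
$$
cannot be split into contributions from the elements. Second, the elliptic proofs need a quasi-orthogonality of successive approximations. This is available for problems with an energy, and for nested inf-sup stable linear Petrov–Galerkin methods [10]. A stabilized discretization of (1.1) is of neither kind.

This paper has three aims:

1. to prove that the time-upwind Galerkin method of [16, 17] is uniformly stable on locally refined, parabolically scaled meshes, in a norm independent of the mesh;
2. to show that its residual estimator is equivalent to the best approximation error plus oscillation;
3. to prove that (1.2) converges linearly and at the optimal rate.

For the first two aims we borrow the main idea of Alphonse, Djurdjevac, Engström and Hansen [1], who study domain decomposition on evolving domains. Building on [5], they work in a space with half a time derivative and exploit two facts. Functions in this space can be cut along an interface and glued back together [1, Lemma 7.1]. Moreover, for solutions of the homogeneous equation the gradient controls the full norm, which makes their Steklov–Poincaré operators coercive [1, Lemma 8.2 and Theorem 8.3]. We prove versions of both facts in which the subdomains are the elements of a space-time mesh; see Sections 4 and 5.

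For the third aim we compare the approximations with averages of earlier approximations; see Section 7. This is a quantitative form of Minty's monotonicity argument, and it needs no quasi-orthogonality.

Optimality refers to the number of elements, among the meshes of Section 3. We do not consider other aspect ratios or the cost of solving the discrete equations. The error is measured on the whole time axis, and the algorithm decides which part of that axis to discretize.

We write $Q=\mathbb R\times\Omega$, and $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(Q)$. A subscript restricts them to a subset. All functions are real valued. The positive constants $c,C$ may change from line to line, but never depend on $f$ or on the adaptive meshes.

## 2. Temporal $H^{1/2}$-setting and weak formulation

Let $\Omega\subset\mathbb R^d$ be a bounded polyhedral Lipschitz domain. Fix nested, conforming, uniformly shape regular triangulations $\mathcal K_0,\mathcal K_1,\dots$ of $\Omega$, in which each simplex has $2^d$ children and the simplices of $\mathcal K_\ell$ have diameter comparable to $2^{-\ell}$. Uniform Freudenthal refinement gives such a sequence. Also fix polynomial degrees $p\ge1$ in space and $q\ge1$ in time.

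We pose the equation for all $t\in\mathbb R$ and recover (1.1) in Remark 2.3. Put
$$
A(t;w,v)=\int_\Omega a(t,x,\nabla w)\cdot\nabla v+b(t,x,w,\nabla w)\,v\,dx .
$$

**Assumption 2.1.** We have $f\in L^2(Q)$, and the coefficients have the following properties.

(i) The maps $a(t,x,\xi)$ and $b(t,x,y,\xi)$ are measurable in $(t,x)$, uniformly Lipschitz in $(y,\xi)$, and vanish at $(y,\xi)=0$.

(ii) There is $\alpha>0$ such that, for a.e. $t$ and all $w,w'\in H^1_0(\Omega)$,
$$
A(t;w,w-w')-A(t;w',w-w')\ge\alpha\|\nabla(w-w')\|^2_{L^2(\Omega)} .
$$

(iii) Either $a(t,x,\xi)=a_0(t,x)\xi$, where the matrix $a_0(t,\cdot)$ is Lipschitz on each simplex of $\mathcal K_0$ uniformly in $t$, or $p=1$ and $a$ is independent of $x$ on each simplex of $\mathcal K_0$.

No symmetry, potential or continuity in time is required. The solution space is
$$
W=H^{1/2}\bigl(\mathbb R;L^2(\Omega)\bigr)\cap L^2\bigl(\mathbb R;H^1_0(\Omega)\bigr),
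$$
with
$$
\|v\|_W^2=\|\nabla v\|^2+|v|_{1/2}^2,\qquad
|v|_{1/2}^2=\int_\Omega\int_{\mathbb R}\int_{\mathbb R}\frac{|v(t,x)-v(s,x)|^2}{|t-s|^2}\,ds\,dt\,dx .
$$
By Friedrichs' inequality, $\|v\|\le C\|\nabla v\|$ on $W$.

Let $\mathcal H$ be the Hilbert transform in time, with multiplier $\mathrm i\operatorname{sgn}\tau$. It is an isometry of $W$ that preserves $\|\nabla\cdot\|$. Plancherel's theorem shows that $\partial_t\colon W\to W^*$ is bounded and that
$$
\langle\partial_tv,v\rangle=0,\qquad\langle\partial_tv,\mathcal Hv\rangle=\tfrac1{2\pi}|v|_{1/2}^2 .\tag{2.1}
$$
Define the Lipschitz continuous map $\mathcal L\colon W\to W^*$ by
$$
\langle\mathcal Lw,v\rangle=\langle\partial_tw,v\rangle+\int_{\mathbb R}A(t;w,v)\,dt .
$$
The test function in the next proof is due to Kaplan [13].

**Lemma 2.2.** *If Assumption 2.1 holds, then there is a unique $u\in W$ with $\mathcal Lu=f$, and*
$$
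c\|u-w\|_W\le\|f-\mathcal Lw\|_{W^*}\le C\|u-w\|_W\quad\text{for all }w\in W.\tag{2.2}
$$

*Proof.* For $e=w-w'$ and $\varepsilon>0$, (2.1) gives
$$
\langle\mathcal Lw-\mathcal Lw',e+\varepsilon\mathcal He\rangle\ge(\alpha-C\varepsilon)\|\nabla e\|^2+\tfrac\varepsilon{2\pi}|e|_{1/2}^2 .
$$
For small $\varepsilon$, the map $(1+\varepsilon\mathcal H)^*\mathcal L$ is therefore strongly monotone and Lipschitz. Hence it is bijective with a Lipschitz inverse. As $1+\varepsilon\mathcal H$ is an isomorphism of $W$, the same holds for $\mathcal L$. ∎

**Remark 2.3.** Consider (1.1) with $u_0\in H_0^1(\Omega)$ and $\Delta u_0\in L^2(\Omega)$. For $t<0$ set
$$
a=\xi,\qquad b=0,\qquad f=(\partial_t-\Delta)\bigl((1+t)_+u_0\bigr).
$$
On $(-\infty,0)$, the function $u-(1+t)_+u_0$ solves the homogeneous heat equation. Its $L^2(\Omega)$-norm is nonincreasing and square integrable, so it vanishes. Thus $u$ solves (1.1) for $t>0$. If the data are only given up to a time $T$, set $a=\xi$ and $b=f=0$ for $t>T$.

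**Remark 2.4.** The equation of [1] on an evolving domain $\Phi_t(\Omega)$ has a scalar diffusion coefficient $\kappa$ and a bounded reaction coefficient $\gamma$. Pulled back to $\Omega$, it reads
$$
\partial_tu-\nabla\cdot(a_0\nabla u)-a_0\nabla\log|\det D\Phi_t|\cdot\nabla u+(\gamma\circ\Phi_t)u=f\circ\Phi_t,
$$
where $a_0=(\kappa\circ\Phi_t)(D\Phi_t)^{-1}(D\Phi_t)^{-\mathrm T}$. If $\kappa$ and $D\Phi_t$ are also uniformly Lipschitz in space, then Assumption 2.1 holds for $e^{-\lambda t}u$ with $\lambda$ large.

## 3. Locally refined space-time meshes

For $\ell\ge0$, let $\mathcal P_\ell$ be the set of closed prisms
$$
[i4^{-\ell},(i+1)4^{-\ell}]\times K,\qquad i\in\mathbb Z,\ K\in\mathcal K_\ell .
$$
The *parent* $\hat P$ of $P\in\mathcal P_\ell$, $\ell\ge1$, is the prism of $\mathcal P_{\ell-1}$ containing it.

To deal with the unbounded time axis, we add a second copy $\mathcal P_{-1}$ of $\mathcal P_0$. The parent of $P\in\mathcal P_0$ is its copy. Prisms in $\mathcal P_{-1}$ are called *dormant*, and discrete functions will vanish on them. A similar device is used for wavelets in [14]. A prism $P\in\mathcal P_\ell$, $\ell\ge-1$, has level $\ell(P)=\ell$ and size $h_P=2^{-\ell}$.

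A mesh is specified by a finite set $\mathcal R$ of *refined* prisms that satisfies
$$
P\in\mathcal R\cap\mathcal P_\ell,\quad\ell\ge0,\quad P'\in\mathcal P_\ell,\quad P\cap P'\neq\emptyset\quad\Longrightarrow\quad\hat P'\in\mathcal R .\tag{3.1}
$$
Its *tree* consists of $\mathcal P_{-1}$ and all children of prisms in $\mathcal R$. The *mesh* $\mathcal T$ is the set of *leaves*, that is, the prisms of the tree that are not in $\mathcal R$. The leaves tile $\overline Q$, and $h=h_{\mathcal T}$ denotes the function equal to $h_P$ on each leaf $P$.

We write $|\mathcal T|=\#\mathcal R$. The number of non-dormant leaves lies between $|\mathcal T|$ and $2^{d+2}|\mathcal T|$. A mesh $\mathcal T_*$ *refines* $\mathcal T$ if $\mathcal R_*\supset\mathcal R$. Since (3.1) is preserved under unions, any two meshes have the common refinement given by $\mathcal R\cup\mathcal R'$.

Leaves that touch differ by at most one level. Indeed, suppose that a leaf $P$ of level $\ell$ touches a leaf of level at least $\ell+2$. Then a child of $P$ touches a refined prism of level $\ell+1$, and (3.1) gives $P\in\mathcal R$, a contradiction.

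For a finite set $\mathcal M\subset\mathcal T$, let $\operatorname{refine}(\mathcal T,\mathcal M)$ be the mesh given by the smallest set that contains $\mathcal R\cup\mathcal M$ and satisfies (3.1). The next lemma adapts the counting argument of [2].

**Lemma 3.1.** *Let $\mathcal T_0=\mathcal P_{-1}$ and $\mathcal T_{k+1}=\operatorname{refine}(\mathcal T_k,\mathcal M_k)$. Then $|\mathcal T_k|\le C\sum_{i<k}\#\mathcal M_i$.*

*Proof.* Fix a point in each prism, and let $\varrho(P,P')$ be the distance $|t-t'|^{1/2}+|x-x'|$ between these points. Call the elements of $\mathcal M_0,\dots,\mathcal M_{k-1}$ marked. Each application of (3.1) leads to a touching prism of one level less. Summing a geometric series, we find $C_1$ with the following two properties.

- For $P\in\mathcal R_k$ of level $j$, there is a marked $M$ with $\ell(M)\ge j$ and $\varrho(P,M)\le C_12^{-j}$.
- For a marked $M$ with $\ell(M)\ge0$, there is an $M'$, marked in an earlier step, with $\ell(M')\ge\ell(M)-1$ and $\varrho(M,M')\le C_12^{-\ell(M)}$.

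The second property is the first one applied to $\hat M$.

For $P$ of level $j$, set $\lambda(P,M)=2^{j-\ell(M)}$ if $\ell(M)\ge j$ and $\varrho(P,M)\le2C_12^{-j}$, and $\lambda(P,M)=0$ otherwise. For fixed $M$, boundedly many $P$ of each level contribute, so $\sum_P\lambda(P,M)\le C$. It therefore suffices to show that $\sum_M\lambda(P,M)\ge1$ for each $P\in\mathcal R_k$, where the sum runs over the marked prisms.

The two properties give a chain of distinct marked prisms $M_1,M_2,\dots$ that starts near $P$ and ends at level $-1$. The level drops by at most one in each step. Hence there is a first $M_r$ of level $j$, and its predecessors have higher levels. Moreover,
$$
\varrho(P,M_n)\le C_12^{-j}\Bigl(1+\sum_{i<n}2^{j-\ell(M_i)}\Bigr).
$$
Let $n\le r$ be the first index with $\sum_{i\le n}2^{j-\ell(M_i)}\ge1$. Then $M_1,\dots,M_n$ all lie within distance $2C_12^{-j}$ of $P$, and so $\sum_{i\le n}\lambda(P,M_i)\ge1$. ∎

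Let $\mathbb P$ be the space of polynomials of degree at most $q$ in $t$ and at most $p$ in $x$. The finite element space $X_{\mathcal T}\subset W$ consists of the continuous functions on $\overline Q$ that belong to $\mathbb P$ on each leaf and vanish on $\mathbb R\times\partial\Omega$ and on the dormant leaves. It has dimension at most $C|\mathcal T|$, and $X_{\mathcal T}\subset X_{\mathcal T_*}$ if $\mathcal T_*$ refines $\mathcal T$.

## 4. Cutting and gluing on space-time meshes

We now show that the half derivative can be distributed over the leaves and reassembled from them. The splitting into near and far pairs below is that of Faermann [9].

**Lemma 4.1.** *For every mesh $\mathcal T$,*
$$
\|h\partial_tw\|\le C|w|_{1/2}\quad\text{for all }w\in X_{\mathcal T}.\tag{4.1}
$$
*Furthermore, if $v\in W$ and $w\in H^1(\mathbb R;L^2(\Omega))$, then*
$$
|v-w|_{1/2}\le C\bigl(|v|_{1/2}+\|h^{-1}(v-w)\|+\|h\partial_tw\|\bigr).\tag{4.2}
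$$

*Proof.* For a.e. $x$, the leaves divide the line $\mathbb R\times\{x\}$ into intervals $J$ with $h^2/4\le|J|\le h^2$. We argue on one such line and then integrate in $x$.

By scaling and equivalence of norms, polynomials of degree $q$ satisfy
$$
|J|\int_J|w'|^2\le C\iint_{J\times J}\frac{|w(t)-w(s)|^2}{|t-s|^2}.
$$
Summing over $J$ gives (4.1).

For (4.2), put $e=v-w$. The pairs $(t,s)$ with $|t-s|\ge\frac14\max\{h(t)^2,h(s)^2\}$ contribute to the squared seminorm of $e$ at most
$$
4\int_{\mathbb R}|e(t)|^2\int_{|t-s|\ge h(t)^2/4}\frac{ds}{|t-s|^2}\,dt=32\int_{\mathbb R}h^{-2}|e|^2\,dt .
$$

For the remaining pairs we may assume, by symmetry, that $|t-s|<h(t)^2/4$, and we treat $v$ and $w$ separately. The part from $v$ is bounded by its seminorm. If $t\in J$, then $s$ lies in the union $J^*$ of $J$ and its two neighbours, since touching leaves differ by at most one level. The difference quotient of $w$ equals $\int_0^1w'(s+\vartheta(t-s))\,d\vartheta$, so Minkowski's inequality yields
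$$
\iint_{J^*\times J^*}\frac{|w(t)-w(s)|^2}{|t-s|^2}\le2|J^*|\int_{J^*}|w'|^2\le C\int_{J^*}h^2|w'|^2 .
$$
Each interval lies in three of the sets $J^*$, and (4.2) follows. ∎

For a leaf $P$ of level $\ell\ge0$, let $\omega_P$ be the set of leaves of level $\ell$ or $\ell-1$ that meet $\hat P$. For a dormant leaf, let $\omega_P=\{P\}$. Each leaf belongs to boundedly many of the sets $\omega_P$. Interpolation operators of the following type also play a central role in [6].

**Lemma 4.2.** *For every mesh $\mathcal T$ there is a linear map $I\colon W\to X_{\mathcal T}$ such that*
$$
\|h^{-1}(v-Iv)\|+\|h\partial_tIv\|+\|Iv\|_W\le C\|v\|_W .\tag{4.3}
$$
*If $\mathcal T_*$ refines $\mathcal T$, $v\in X_{\mathcal T_*}$ and $\omega_P\subset\mathcal T_*$, then $Iv=v$ on $P$.*

*Proof.* For a point $z\in\overline Q$, fix a leaf $P(z)$ of lowest level containing $z$. Set $\lambda_zv=0$ if $P(z)$ is dormant or $z\in\mathbb R\times\partial\Omega$. Otherwise, let $\lambda_zv$ be the value at $z$ of the $L^2(P(z))$-projection of $v$ onto $\mathbb P$.

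Call a Lagrange node of the uniform mesh $\mathcal P_\ell$, $\ell\ge0$, *available* if all prisms of $\mathcal P_\ell$ containing it belong to the tree. Put $v_{-1}=0$. Let $v_\ell$ be the continuous piecewise $\mathbb P$ function on $\mathcal P_\ell$ that equals $\lambda_zv$ at the available nodes and $v_{\ell-1}(z)$ at the other nodes.

The difference $v_\ell-v_{\ell-1}$ is a finite combination of nodal basis functions at available interior nodes, and these functions lie in $X_{\mathcal T}$. The sequence is eventually constant, and we define $Iv$ as its limit. A leaf $P$ of level $\ell$ contains no available node of higher level, so $Iv=v_\ell$ on $P$. In particular, $Iv=0$ on dormant leaves.

Let $P$ be a leaf of level $\ell\ge0$ and $z$ one of its nodes. If $z$ is available, then $P(z)\in\omega_P$. If it is not, then $z$ lies in a prism $P'\in\mathcal P_\ell$ outside the tree. By (3.1), $\hat P'$ belongs to the tree, so it is a leaf and lies in $\omega_P$. There are two cases.

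- If $\ell=0$, then $\hat P'$ is dormant and $Iv(z)=0$.
- If $\ell\ge1$, then $z$ lies on the common face $F=\hat P\cap\hat P'$, which may have any dimension. By (3.1), all nodes $z'$ of level $\ell-1$ on $F$ are available, and hence $P(z')\in\omega_P$. Thus $Iv(z)$ is the value at $z$ of the Lagrange interpolant on $F$ of the numbers $\lambda_{z'}v$.

If $v\in X_{\mathcal T_*}$ and $\omega_P\subset\mathcal T_*$, then $v$ belongs to $\mathbb P$ on every leaf in $\omega_P$ and vanishes on the dormant ones. In each of the above cases this gives $Iv(z)=v(z)$, which proves the last assertion.

To prove (4.3), extend $v$ by zero to $\mathbb R^{1+d}$ and put
$$
g(t,x)=|\nabla v(t,x)|+\Bigl(\int_{\mathbb R}\frac{|v(t,x)-v(s,x)|^2}{|t-s|^2}\,ds\Bigr)^{1/2}.
$$
Let $g^*$ be the uncentred maximal function of $g$ over parabolic cylinders. The Hardy–Littlewood theorem gives $\|g^*\|\le C\|v\|_W$.

The difference between $v$ and its time average over an interval $J$ is at most $|J|^{1/2}g$ on $J$. Together with the spatial Poincaré inequality, this gives
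$$
\|v-v_P\|_P\le Ch_P\|g\|_P,\qquad
\frac1{|D_P|}\int_{D_P}|v-v_{D_P}|\le Ch_P\inf_Pg^*.\tag{4.4}
$$
Here $v_P$ and $v_{D_P}$ are mean values, and $D_P$ is a parabolic cylinder centred in $P$ with radius a fixed large multiple of $h_P$. We take it to contain the leaves in $\omega_P$.

Each number $\lambda_zv$ used on $P$ satisfies
$$
|\lambda_zv-v_{D_P}|\le Ch_P\inf_Pg^*.
$$
If $\lambda_zv$ is defined by a projection, this follows from (4.4) and equivalence of norms on $\mathbb P$. The value zero is prescribed only if $\hat P$ touches the lateral boundary or $\ell(P)\le0$. In both cases a fixed proportion of $D_P$ lies outside $Q$, where $v=0$, so (4.4) also bounds $|v_{D_P}|$.

Lagrange interpolation is bounded and reproduces constants. Hence $|Iv-v_{D_P}|\le Ch_P\inf_Pg^*$ on $P$. By (4.4) and inverse inequalities,
$$
h_P^{-1}\|v-Iv\|_P+\|\nabla Iv\|_P+h_P\|\partial_tIv\|_P\le C\|g^*\|_P .
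$$
Square and sum over the leaves. The bound for $|Iv|_{1/2}$ then follows from (4.2) with $w=Iv$. ∎

## 5. The discrete problem and its coercivity

For $w\in X_{\mathcal T}$, define the residual leaf by leaf as
$$
r(w)=f-\partial_tw+\nabla\cdot a(\cdot,\nabla w)-b(\cdot,w,\nabla w).
$$
This function does not change if $w$ is viewed on a finer mesh.

Let $w,w'\in X_{\mathcal T}$ and $e=w-w'$. Then
$$
r(w')-r(w)=\partial_te+\rho,\qquad\text{where}\quad\|h\rho\|\le C_0\|\nabla e\|.\tag{5.1}
$$
In the first case of Assumption 2.1(iii), the divergence term is bounded by a spatial inverse inequality. In the second case it vanishes. The term containing $b$ is bounded by Friedrichs' inequality, as $h\le2$.

Fix $0<\delta\le\alpha/C_0^2$; all later constants may depend on $\delta$. The time-upwind method is to find $u_{\mathcal T}\in X_{\mathcal T}$ such that
$$
B_{\mathcal T}(u_{\mathcal T};v)=0\quad\text{for all }v\in X_{\mathcal T},\tag{5.2}
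$$
where
$$
B_{\mathcal T}(w;v)=\langle\mathcal Lw-f,v\rangle-\delta\bigl(h^2r(w),\partial_tv\bigr).
$$
In other words, the equation is tested with $v+\delta h^2\partial_tv$. Only local integrals appear, and neither $\mathcal H$ nor the $H^{1/2}$-norm has to be computed.

The natural norm of the scheme is $\|e\|_{\mathcal T}^2=\|\nabla e\|^2+\|h\partial_te\|^2$. By (4.1),
$$
\|e\|_{\mathcal T}\le C\|e\|_W\quad\text{for all }e\in X_{\mathcal T}.\tag{5.3}
$$

**Lemma 5.1.** *If Assumption 2.1 holds, then*
$$
B_{\mathcal T}(w;w-w')-B_{\mathcal T}(w';w-w')\ge c\|w-w'\|_{\mathcal T}^2\quad\text{for all }w,w'\in X_{\mathcal T}.\tag{5.4}
$$
*In particular, (5.2) has a unique solution.*

*Proof.* Put $e=w-w'$. By (2.1) and (5.1), the left-hand side is at least
$$
\alpha\|\nabla e\|^2+\delta\|h\partial_te\|^2-\delta C_0\|\nabla e\|\,\|h\partial_te\|\ge\tfrac\alpha2\|\nabla e\|^2+\tfrac\delta2\|h\partial_te\|^2 .
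$$
A continuous, strongly monotone map on a finite-dimensional space is bijective. ∎

The norm in (5.4) depends on the mesh and loses control of the time derivative under refinement. The next theorem recovers the full norm from the equation. It is the discrete counterpart of [1, Lemma 8.2 and Theorem 8.3].

**Theorem 5.2.** *Suppose that Assumption 2.1 holds. For all meshes $\mathcal T$ and all $w,w'\in X_{\mathcal T}$,*
$$
\|w-w'\|_W\le C\sup_{v\in X_{\mathcal T},\ \|v\|_W\le1}\bigl(B_{\mathcal T}(w;v)-B_{\mathcal T}(w';v)\bigr).
$$

*Proof.* Denote the supremum by $\Lambda$ and put $e=w-w'$. We isolate the time derivative in $B_{\mathcal T}(w;v)-B_{\mathcal T}(w';v)$ and bound the other terms by Assumption 2.1(i), (5.1) and (5.3). This gives
$$
(\partial_te,v)\le(\Lambda+C\|e\|_{\mathcal T})\|v\|_W\quad\text{for all }v\in X_{\mathcal T}.
$$
Choose $v=I\mathcal He$. By (2.1) and (4.3),
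$$
\tfrac1{2\pi}|e|_{1/2}^2=(\partial_te,v)+\bigl(h\partial_te,h^{-1}(\mathcal He-v)\bigr)\le C(\Lambda+\|e\|_{\mathcal T})\|e\|_W .
$$
Since also $\|\nabla e\|^2\le\|e\|_{\mathcal T}\|e\|_W$, we obtain
$$
\|e\|_W\le C(\Lambda+\|e\|_{\mathcal T}).
$$
By (5.4), $c\|e\|_{\mathcal T}^2\le\Lambda\|e\|_W$, and Young's inequality finishes the proof. ∎

## 6. The residual error estimator

Let $\mathcal F$ be the set of $d$-dimensional intersections of two leaves that are parallel to the time axis. Each $F\in\mathcal F$ is a face of the finer of its two leaves, whose size we denote by $h_F$. For $w\in X_{\mathcal T}$, let $j(w)$ be the sum of the two outward normal components of $a(\cdot,\nabla w)$ on $F$. Define
$$
\eta_P(w)^2=h_P^2\|r(w)\|_P^2+h_P\sum_{F\subset\partial P}\|j(w)\|_F^2,\qquad
\eta_{\mathcal T}(w;\mathcal U)^2=\sum_{P\in\mathcal U}\eta_P(w)^2 ,
$$
and write $\eta_{\mathcal T}(w)$ when $\mathcal U=\mathcal T$. If $f$ has bounded support, only finitely many indicators are nonzero.

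The oscillation is
$$
\operatorname{osc}_{\mathcal T}(w)^2=\|h(r(w)-\Pi r(w))\|^2+\sum_{F\in\mathcal F}h_F\|j(w)-\Pi j(w)\|_F^2,
$$
where $\Pi$ is the $L^2$-projection onto $\mathbb P$ on each leaf or face. For a linear equation whose coefficients are constant on each prism of $\mathcal P_0$, it reduces to $\|h(f-\Pi f)\|$.

Integration by parts in space gives
$$
\langle f-\mathcal Lw,v\rangle=(r(w),v)-\sum_{F\in\mathcal F}\int_Fj(w)\,v\quad\text{for all }v\in W.\tag{6.1}
$$
With the scaled spatial trace inequality, this implies
$$
|\langle f-\mathcal Lw,v\rangle|\le C\sum_{P\in\mathcal T}\eta_P(w)\bigl(h_P^{-1}\|v\|_P+\|\nabla v\|_P\bigr).\tag{6.2}
$$

**Lemma 6.1.** *Let Assumption 2.1 hold, and let $\mathcal T_*$ refine $\mathcal T$. For $w,w'\in X_{\mathcal T}$ and $\mathcal U\subset\mathcal T$,*
$$
|\eta_{\mathcal T}(w;\mathcal U)-\eta_{\mathcal T}(w';\mathcal U)|\le C\|w-w'\|_{\mathcal T},\tag{6.3}
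$$
$$
\eta_{\mathcal T}(w;\mathcal T\setminus\mathcal T_*)^2\le2\bigl(\eta_{\mathcal T}(w)^2-\eta_{\mathcal T_*}(w)^2\bigr).\tag{6.4}
$$
*On the common leaves of $\mathcal T$ and $\mathcal T_*$, the indicators of $w$ coincide.*

*Proof.* For (6.3), use (5.1) for the volume terms. For the face terms, use the Lipschitz continuity of $a$ and the inverse inequality $h_P^{1/2}\|\nabla e\|_F\le C\|\nabla e\|_P$ for $e=w-w'$.

By Assumption 2.1(iii), the flux of $w$ has no jumps inside a leaf of $\mathcal T$. Refinement therefore changes only the weights $h_P$, and it at least halves them on $\mathcal T\setminus\mathcal T_*$. This gives the remaining claims. ∎

**Lemma 6.2.** *If Assumption 2.1 holds, then*
$$
\|u-u_{\mathcal T}\|_W\le C\eta_{\mathcal T}(u_{\mathcal T}).\tag{6.5}
$$
*If $\mathcal T_*$ refines $\mathcal T$, then there is a set $\mathcal U$ with $\mathcal T\setminus\mathcal T_*\subset\mathcal U\subset\mathcal T$ and $\#\mathcal U\le C\#(\mathcal T\setminus\mathcal T_*)$ such that*
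$$
\|u_{\mathcal T_*}-u_{\mathcal T}\|_W\le C\eta_{\mathcal T}(u_{\mathcal T};\mathcal U).\tag{6.6}
$$
*Moreover,*
$$
\eta_{\mathcal T_*}(u_{\mathcal T_*})\le C\eta_{\mathcal T}(u_{\mathcal T}).\tag{6.7}
$$

*Proof.* For $v\in W$, equation (5.2) with the test function $Iv$ gives
$$
\langle f-\mathcal Lu_{\mathcal T},v\rangle=\langle f-\mathcal Lu_{\mathcal T},v-Iv\rangle-\delta\bigl(h^2r(u_{\mathcal T}),\partial_tIv\bigr).
$$
By (6.2) and (4.3), this is at most $C\eta_{\mathcal T}(u_{\mathcal T})\|v\|_W$. Now (6.5) follows from (2.2).

Next, let $\mathcal U=\{P\in\mathcal T:\omega_P\not\subset\mathcal T_*\}$. It has the stated size and contains $\mathcal T\setminus\mathcal T_*$. Write $h_*=h_{\mathcal T_*}$. For $v\in X_{\mathcal T_*}$, subtracting $B_{\mathcal T}(u_{\mathcal T};Iv)=0$ gives
$$
B_{\mathcal T_*}(u_{\mathcal T};v)=\langle\mathcal Lu_{\mathcal T}-f,v-Iv\rangle-\delta\bigl(r(u_{\mathcal T}),h_*^2\partial_tv-h^2\partial_tIv\bigr).
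$$
On the leaves outside $\mathcal U$ we have $Iv=v$ and $h_*=h$, and everywhere $h_*\le h$. Hence (6.2), (4.3) and (4.1) on $\mathcal T_*$ bound the right-hand side by $C\eta_{\mathcal T}(u_{\mathcal T};\mathcal U)\|v\|_W$. Theorem 5.2 on $\mathcal T_*$ yields (6.6).

Finally, (6.7) follows from (6.3) on $\mathcal T_*$, together with (5.3), (6.4) and (6.6). ∎

The best total error on a mesh is
$$
\sigma(\mathcal T)=\inf_{w\in X_{\mathcal T}}\bigl(\|u-w\|_W+\operatorname{osc}_{\mathcal T}(w)\bigr).
$$
This quantity does not refer to the discrete equation (5.2).

**Theorem 6.3.** *Suppose that Assumption 2.1 holds. Then, for every mesh,*
$$
\sigma(\mathcal T)\le\|u-u_{\mathcal T}\|_W+\operatorname{osc}_{\mathcal T}(u_{\mathcal T})\le C\eta_{\mathcal T}(u_{\mathcal T})\le C\sigma(\mathcal T).
$$

*Proof.* Only the last inequality needs proof, in view of (6.5). Fix $w\in X_{\mathcal T}$, write $r=r(w)$ and $j=j(w)$, and put $\mathcal E=\|u-w\|_W+\operatorname{osc}_{\mathcal T}(w)$. We first show that $\eta_{\mathcal T}(w)\le C\mathcal E$, using bubble functions as in [22].

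On each leaf let $v=h_P^2\psi_P\Pi r$, where $\psi_P$ is the standard polynomial bubble vanishing on $\partial P$. Inverse inequalities and (4.2) give
$$
\|v\|_W+\|h^{-1}v\|\le C\bigl(\|\nabla v\|+\|h^{-1}v\|+\|h\partial_tv\|\bigr)\le C\|h\Pi r\|.
$$
By equivalence of norms, (6.1) and (2.2),
$$
c\|h\Pi r\|^2\le(\Pi r,v)=\langle f-\mathcal Lw,v\rangle-(r-\Pi r,v)\le C\mathcal E\|h\Pi r\|.
$$
Thus $\|hr\|\le C\mathcal E$.

Each $F\in\mathcal F$ is the common face of two prisms of size $h_F$, and each of these lies in one leaf. Let $v_F$ be the standard piecewise polynomial extension of $h_F\psi_F\Pi j$ to these two prisms, where $\psi_F$ is the bubble of $F$. It vanishes on the boundary of their union, and $\|v_F\|\le Ch_F^{3/2}\|\Pi j\|_F$.

Put $v=\sum_Fv_F$ and $S^2=\sum_Fh_F\|\Pi j\|_F^2$. The supports have bounded overlap, so $\|v\|_W+\|h^{-1}v\|\le CS$ as before. By (6.1),
$$
cS^2\le\sum_F\int_F(\Pi j)\,v=(r,v)-\langle f-\mathcal Lw,v\rangle-\sum_F\int_F(j-\Pi j)\,v\le C\mathcal ES .
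$$
Hence $\eta_{\mathcal T}(w)\le C\mathcal E$.

Now (2.2) and (4.1) give $|B_{\mathcal T}(w;v)|\le C\mathcal E\|v\|_W$ for all $v\in X_{\mathcal T}$. Theorem 5.2 yields $\|w-u_{\mathcal T}\|_W\le C\mathcal E$, and then (6.3) and (5.3) yield $\eta_{\mathcal T}(u_{\mathcal T})\le C\mathcal E$. Take the infimum over $w$. ∎

## 7. Convergence and optimality of the adaptive scheme

Fix $\theta\in(0,1)$ and start from $\mathcal T_0=\mathcal P_{-1}$. For $k=0,1,\dots$, the scheme performs the following steps.

1. Compute $u_k=u_{\mathcal T_k}$ from (5.2), and put $\eta_k=\eta_{\mathcal T_k}(u_k)$.
2. Choose a set $\mathcal M_k\subset\mathcal T_k$ of minimal cardinality with
$$
\eta_{\mathcal T_k}(u_k;\mathcal M_k)^2\ge\theta\eta_k^2 .\tag{7.1}
$$
3. Set $\mathcal T_{k+1}=\operatorname{refine}(\mathcal T_k,\mathcal M_k)$.

The sets $\mathcal M_k$ are finite because $\theta<1$. From here on, $u_0$ denotes the first iterate.

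The convergence proof uses an elementary fact: a long bounded sequence in a Hilbert space has consecutive blocks with almost equal means.

**Lemma 7.1.** *Let $M\ge1$ be an integer and $n=(M+1)^{M(M+1)}$. Let $x_0,\dots,x_{n-1}$ lie in a ball of radius $R$ in a Hilbert space. Then there are consecutive blocks of indices $J_0,\dots,J_M$ of equal length whose means $m_i=(\#J_i)^{-1}\sum_{k\in J_i}x_k$ satisfy*
$$
\|m_i-m_0\|\le R\sqrt{2/M}\qquad\text{for }i=1,\dots,M .
$$

*Proof.* We may assume that the ball is centred at zero. Put $D=M(M+1)$. For $g=0,\dots,D$, divide the indices into $(M+1)^g$ consecutive blocks of equal length. Let $s_g\in[0,R^2]$ be the average of the squared norms of the block means.

By Pythagoras' theorem, $s_{g+1}-s_g$ is the average, over the blocks $J$ of generation $g$, of
$$
\frac1{M+1}\sum_{i=0}^M\|m_i-m_J\|^2 .
$$
Here $m_J$ is the mean over $J$ and the $m_i$ are the means over its sub-blocks. One of the $D$ increments is at most $R^2/D$. Hence some block satisfies $\sum_i\|m_i-m_J\|^2\le R^2/M$, and the claim follows. ∎

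**Theorem 7.2.** *Suppose that Assumption 2.1 holds. For every $\theta\in(0,1)$ there are $C>0$ and $\mu\in(0,1)$, independent of $f$, such that*
$$
\eta_{\ell+k}\le C\mu^k\eta_\ell\quad\text{for all }k,\ell\ge0 .
$$
*In particular, $\|u-u_k\|_W\le C\mu^k\|f\|$.*

*Proof.* Fix $\ell$ and write $\eta=\eta_\ell$. By (6.5) and (6.7),
$$
\eta_k+\|u-u_k\|_W\le C\eta\quad\text{for all }k\ge\ell .\tag{7.2}
$$
We show that $\eta_{\ell+n}\le\eta/2$ for an $n$ independent of $\ell$ and $f$. Together with (6.7) and $\eta_0=2\|f\|$, this proves the theorem. The constants below do not depend on the integer $M$, which is chosen at the end.

*Step 1: a comparison function.* Apply Lemma 7.1 in $W$ to $u_\ell,\dots,u_{\ell+n-1}$, and put $m=m_0$. By (7.2) and convexity,
$$
\|u-m\|_W\le C\eta,\qquad\|m_i-m\|_W\le CM^{-1/2}\eta\quad\text{for }i=1,\dots,M .\tag{7.3}
$$
The spaces are nested, so $m\in X_{\mathcal T_k}$ for all $k\ge\min J_1$. For these $k$, set $E_k=\eta_{\mathcal T_k}(m)^2$. By (6.4) this sequence is nonincreasing, and by (6.3), (5.3), (7.2) and (7.3) it is bounded by $C\eta^2$.

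Therefore one of the $M$ blocks $J_1,\dots,J_M$, say $J_i=\{k_1,\dots,k_2-1\}$, satisfies
$$
E_{k_1}-E_{k_2}\le C\eta^2/M .\tag{7.4}
$$
Write $h_k=h_{\mathcal T_k}$. Let $G$ be the union of the leaves common to $\mathcal T_{k_1}$ and $\mathcal T_{k_2}$. For $k_1\le k\le k_2$ we have $h_k=h_{k_1}$ on $G$, and $h_k\le h_{k_1}$ everywhere. By (6.4) and (7.4),
$$
\|h_{k_1}r(m)\|_{Q\setminus G}\le CM^{-1/2}\eta .\tag{7.5}
$$

*Step 2: one approximation is close to $m$.* Let $k\in J_i$. Since $B_{\mathcal T_k}(u_k;u_k-m)=0$, inequality (5.4) gives
$$
c\|u_k-m\|_{\mathcal T_k}^2\le\langle f-\mathcal Lm,u_k-m\rangle+\delta\bigl(h_k^2r(m),\partial_t(u_k-m)\bigr).
$$
We have $\|h_k\partial_t(u_k-m)\|\le C\eta$ by (4.1), (7.2) and (7.3). Thus (7.5) bounds the integral over $Q\setminus G$ in the last term by $CM^{-1/2}\eta^2$.

The remaining terms are affine in $u_k$, with coefficients independent of $k\in J_i$. Averaging over the block therefore gives
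$$
\frac c{\#J_i}\sum_{k\in J_i}\|u_k-m\|_{\mathcal T_k}^2\le\langle f-\mathcal Lm,m_i-m\rangle+\delta\bigl(h_{k_2}^2r(m),\partial_t(m_i-m)\bigr)_G+CM^{-1/2}\eta^2 .
$$
The first term on the right is at most $CM^{-1/2}\eta^2$ by (2.2) and (7.3). Since $m_i-m\in X_{\mathcal T_{k_2}}$, estimate (4.1) bounds the second by
$$
CE_{k_2}^{1/2}\|m_i-m\|_W\le CM^{-1/2}\eta^2 .
$$
Consequently, there is a $k\in J_i$ with
$$
\|u_k-m\|_{\mathcal T_k}\le CM^{-1/4}\eta .\tag{7.6}
$$

*Step 3: its estimator is small.* For this $k$, every marked leaf is refined, so (6.4) and (7.4) give
$$
\eta_{\mathcal T_k}(m;\mathcal M_k)^2\le2(E_k-E_{k+1})\le C\eta^2/M .
$$
By (7.1), (6.3) and (7.6),
$$
\theta^{1/2}\eta_k\le\eta_{\mathcal T_k}(m;\mathcal M_k)+C\|u_k-m\|_{\mathcal T_k}\le CM^{-1/4}\eta .
$$
Finally, (6.7) yields $\eta_{\ell+n}\le C\theta^{-1/2}M^{-1/4}\eta$. This is at most $\eta/2$ if $M$ is large enough. ∎

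It remains to compare the adaptive meshes with all other meshes. For $s>0$, put
$$
|u|_s=\sup_{N\ge0}\,(N+1)^s\inf_{|\mathcal T|\le N}\sigma(\mathcal T).
$$
This quantity is finite exactly when suitably chosen meshes with $N$ elements achieve a total error of order $N^{-s}$. With the results above in hand, the last step follows the comparison argument of [20, 4, 3].

**Theorem 7.3.** *Suppose that Assumption 2.1 holds. There is $\theta_*>0$, independent of $f$ and $s$, with the following property. For all $0<\theta\le\theta_*$ and all $s>0$,*
$$
\|u-u_k\|_W+\operatorname{osc}_{\mathcal T_k}(u_k)\le C\,|u|_s\,(|\mathcal T_k|+1)^{-s}\quad\text{for all }k\ge0,
$$
*where $C$ may depend on $\theta$ and $s$. Thus the scheme attains every algebraic rate that any sequence of meshes attains.*

*Proof.* Assume that $|u|_s<\infty$ and $\eta_k>0$, since otherwise there is nothing to prove. Then $\eta_i>0$ for all $i\le k$, by (6.7).

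Let $i<k$, let $\mathcal T_*$ refine $\mathcal T_i$, and let $\mathcal U$ be the set from Lemma 6.2. Split $\eta_i^2$ into refined and unrefined leaves. On the latter, apply (6.3) on $\mathcal T_*$, followed by (5.3) and (6.6). This gives
$$
\eta_i^2\le C_2\,\eta_{\mathcal T_i}(u_i;\mathcal U)^2+2\eta_{\mathcal T_*}(u_{\mathcal T_*})^2
$$
with a constant $C_2\ge1$. Put $\theta_*=1/(2C_2)$. If $\eta_{\mathcal T_*}(u_{\mathcal T_*})\le\eta_i/2$, then $\mathcal U$ satisfies the marking criterion (7.1) at step $i$. Minimality of $\mathcal M_i$ then gives
$$
\#\mathcal M_i\le\#\mathcal U\le C\#(\mathcal T_i\setminus\mathcal T_*).\tag{7.7}
$$

We now construct such a mesh $\mathcal T_*$. By (6.7) and Theorem 6.3, there is $C_3$ such that $\eta_{\mathcal T_*}(u_{\mathcal T_*})\le C_3\sigma(\mathcal T')$ whenever $\mathcal T_*$ refines $\mathcal T'$. Let $N\ge0$ be the smallest integer with
$$
(N+1)^{-s}|u|_s\le\eta_i/(4C_3).
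$$
Then $N\le C(|u|_s/\eta_i)^{1/s}$, and there is a mesh $\mathcal T'$ with $|\mathcal T'|\le N$ and $\sigma(\mathcal T')\le\eta_i/(2C_3)$.

Let $\mathcal T_*$ be given by $\mathcal R_i\cup\mathcal R'$. Its estimator is at most $\eta_i/2$, and $\mathcal T_i\setminus\mathcal T_*\subset\mathcal R'$. Hence (7.7) yields
$$
\#\mathcal M_i\le C(|u|_s/\eta_i)^{1/s}.
$$
By Lemma 3.1 and Theorem 7.2,
$$
|\mathcal T_k|\le C|u|_s^{1/s}\sum_{i<k}\eta_i^{-1/s}\le C|u|_s^{1/s}\eta_k^{-1/s}\sum_{i<k}\mu^{(k-i)/s}\le C|u|_s^{1/s}\eta_k^{-1/s}.
$$
We also have $\eta_k\le C\sigma(\mathcal T_0)\le C|u|_s$. Therefore $\eta_k\le C|u|_s(|\mathcal T_k|+1)^{-s}$, and Theorem 6.3 completes the proof. ∎
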